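\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}{Question}

\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\KL}[2]{D\left(#1\,\middle\|\,#2\right)}
\newcommand{\FI}[3][]{I_{#1}\left(#2\,\middle\|\,#3\right)}
\newcommand{\G}{\mathcal{G}}
\newcommand{\tmix}{T_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}

\title{Optimal mixing of Glauber dynamics via anchored entropic independence for all arities}
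\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Gibbs distribution on $n$ variables with arbitrary many-body interactions. We prove that it satisfies approximate tensorization of entropy, with an absolute constant, as soon as the oscillations of the interaction terms containing any one variable sum to at most $1/10$. The arities of the terms, the degrees, the alphabets and the external fields are unrestricted. Under this condition we obtain:
\begin{itemize}
\item $O(n\log n)$ mixing time of the Glauber dynamics, in particular for every constraint system of maximum degree $\Delta$ at inverse temperature $\beta\le 1/(10\Delta)$;
\item a dimension-free form of the Holley--Stroock perturbation lemma for logarithmic Sobolev inequalities on product spaces.
\end{itemize}
For interactions of arity $r$, Dobrushin's classical criterion requires a temperature higher by a factor of order $r$.

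The proof introduces a variant of entropic independence, called \emph{anchored entropic independence}, whose local-to-global theorem loses only a constant factor. To verify it, we use an Edwards--Sokal coupling to split a linear statistic into a free part, which the Glauber dynamics controls, and a frozen part, which is sharply concentrated.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many high-dimensional distributions arise by reweighting independent variables with a collection of local terms. Let $V$ be a set of $n\ge 1$ variables. Each $v\in V$ has a finite alphabet $Q_v$ and a strictly positive distribution $\pi_v$ on $Q_v$, its \emph{external field}. Put $\Omega=\prod_v Q_v$ and $\pi=\bigotimes_v\pi_v$. A \emph{many-body spin system} also has finitely many \emph{factors}. Factor $a$ consists of a nonempty \emph{scope} $S_a\subseteq V$ and a function $\phi_a:\Omega\to\mathbb R$ that depends only on the coordinates in $S_a$. Its \emph{arity} is $|S_a|$. The \emph{Gibbs distribution} and the \emph{partition function} are
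\[
\mu(x)=\frac{\pi(x)e^{\Phi(x)}}{Z},\qquad Z=\sum_{x\in\Omega}\pi(x)e^{\Phi(x)},\qquad\text{where }\Phi=\sum_a\phi_a .
\]
Write $\osc f=\sup f-\inf f$. The \emph{local strength} of the system is
\begin{equation}\label{eq:norm}
\|\Phi\|=\max_{v\in V}\sum_{a:\,v\in S_a}\osc\phi_a .
\end{equation}
This is the usual norm on absolutely summable interactions in statistical mechanics.

The \emph{Glauber dynamics} for $\mu$ repeatedly chooses a uniformly random variable and redraws it from its conditional distribution given all the others. Its mixing time $\tmix(\eps)$ is the number of steps needed to come within total variation distance $\eps$ of $\mu$ from the worst initial state.

For pairwise interactions, the number of terms that contain a variable is no longer an obstacle to proving rapid mixing. Building on spectral independence~\cite{ALO} and on the bounded-degree theorem of Chen, Liu and Vigoda~\cite{CLV}, Chen, Feng, Yin and Zhang~\cite{CFYZ} obtained the optimal spectral gap for anti-ferromagnetic two-spin systems in the uniqueness regime, for all degrees. For the hardcore and Ising models, $O(n\log n)$ mixing followed~\cite{CFYZ22,CE}; see also~\cite{EI2}.

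The number of variables that a term contains has been harder to handle. Dobrushin's criterion, in its standard form~\cite[Proposition~8.8]{Georgii}, asks that
\begin{equation}\label{eq:dob}
\max_{v\in V}\sum_{a:\,v\in S_a}(|S_a|-1)\osc\phi_a<2 ,
\end{equation}
so it charges each factor once for every other variable in its scope. The Holley--Stroock lemma~\cite{HS} charges each factor only once, but it loses $\exp(\sum_a\osc\phi_a)$, which is typically exponential in $n$. One would like a criterion that is local, like the first, and independent of the arity, like the second.

\begin{question}\label{q:main}
Is there an absolute constant $c>0$ such that the Glauber dynamics mixes in $O(n\log n)$ steps for every many-body spin system with $\|\Phi\|\le c$?
\end{question}

Two systems with a single factor show why the usual tools do not answer this. In both, the variables are uniform on $\{-1,+1\}$ and $\|\Phi\|=c$.
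\begin{itemize}
\item For $\phi=\frac c2x_1\cdots x_r$, the Dobrushin matrix has spectral radius $(r-1)\tanh(c/2)$, and the discrete Hessian of $\phi$ has operator norm $(r-1)c/2$.
\item For $\phi=\frac c2x_0\operatorname{Maj}(x_1,\dots,x_r)$ with $r$ odd, the total influence of $x_0$ on the other variables under $\mu$ is of order $\sqrt r$.
\end{itemize}
So none of these quantities is bounded in terms of $\|\Phi\|$. In addition, a system of large arity need not split into small components when a constant fraction of its variables is left free, and the argument of~\cite{CLV} relies on such a splitting.

\subsection{Results for many-body spin systems}

We answer Question~\ref{q:main} affirmatively.

\begin{theorem}\label{thm:mix}
For every many-body spin system on $n$ variables with $\|\Phi\|\le 1/10$, and every $\eps\in(0,1/2]$, the Glauber dynamics satisfies
\[
\tmix(\eps)\le 45\,n\log\frac n\eps .
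\]
\end{theorem}

The theorem comes from an entropy inequality. For $F\ge0$, let $\Ent_\mu F=\mu(F\log F)-\mu(F)\log\mu(F)$. Let $\Ent_vF$ be the same quantity for the conditional distribution of $x_v$ given the other coordinates.

\begin{theorem}[approximate tensorization of entropy]\label{thm:AT}
For each $c\in(0,1/10]$ there is a constant $K(c)\le 20$, with $K(c)=1+O(\sqrt c)$ as $c\to0$, such that every many-body spin system with $\|\Phi\|\le c$ satisfies
\begin{equation}\label{eq:AT}
\Ent_\mu F\le K(c)\sum_{v\in V}\mu(\Ent_vF)\qquad\text{for all }F:\Omega\to[0,\infty).
\end{equation}
\end{theorem}

\begin{remark}
The order $n\log n$ is optimal already for independent uniform bits. The hypothesis is optimal up to the numerical constant: the Curie--Weiss model with $\phi_{uv}=\frac\beta nx_ux_v$ has $\|\Phi\|<2\beta$ and mixes exponentially slowly when $\beta>1$~\cite[Chapter~15]{LP}. Hence $1/10$ cannot be replaced by any number larger than $2$. We do not determine the best constant. In particular, the theorem does not recover the sharp thresholds known for specific pairwise models.
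\end{remark}

\begin{example}[constraint systems]
Take any collection of constraints in which each variable occurs at most $\Delta$ times, and give an assignment that violates $m$ constraints the weight $e^{-\beta m}$. Then $\|\Phi\|\le\beta\Delta$, so Theorem~\ref{thm:mix} applies for $\beta\le1/(10\Delta)$, whatever the predicates and their arities. For arity $r$, condition~\eqref{eq:dob} needs $\beta=O(1/(r\Delta))$.
\end{example}

\begin{example}[bipartite hardcore model]
Consider the hardcore model with fugacities $\lambda_u>0$ on a bipartite graph with sides $L$ and $R$. Its marginal on $L$ has one factor for each non-isolated $w\in R$, namely $\log(1+\lambda_w)$ times the indicator that no neighbor of $w$ is occupied. The Glauber dynamics for this marginal therefore mixes optimally if $\sum_{w\sim u}\log(1+\lambda_w)\le1/10$ for every $u\in L$. The fugacities on $L$ and the degrees on $R$ are arbitrary.
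\end{example}

The constant in~\eqref{eq:AT} does not depend on the alphabets or the fields, so the inequality passes to continuous spaces. This gives a local version of the Holley--Stroock lemma, in which the perturbation need not even be continuous.

\begin{corollary}\label{cor:HS}
For each $v\in V$, let $\pi_v$ be a probability measure on $\mathbb R^{d_v}$ with $\Ent_{\pi_v}(f^2)\le C\,\pi_v(|\nabla f|^2)$ for all bounded smooth $f$. Let $\mu\propto e^\Phi\pi$, where the factors are bounded and measurable and $\|\Phi\|\le1/10$. Then $\Ent_\mu(f^2)\le 23\,C\,\mu(|\nabla f|^2)$ for all bounded smooth $f$.
\end{corollary}

\begin{corollary}\label{cor:count}
Suppose that $\|\Phi\|\le1/10$ and $\eps\in(0,1/2]$. Then $Z$ can be estimated within a factor $1\pm\eps$, with probability at least $3/4$, using $O(n^2\eps^{-2}\log(n/\eps))$ single-site updates and $O(n\eps^{-2})$ evaluations of $\Phi$.
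\end{corollary}

\subsection{Results for entropically independent joint distributions}

Let $\mu$ now be any distribution of full support on $\Omega$. For $\Lambda\subseteq V$ and a configuration $\tau$ on $\Lambda$, let $\mu^\tau$ be the conditional distribution of the variables in $V\setminus\Lambda$ given $\tau$. We call it a \emph{pinning} of $\mu$. Subscripts denote marginals, and $x_{-v}$ is the restriction of $x$ to $V\setminus\{v\}$. Write $\KL\nu\mu$ for relative entropy, and set
\[
\FI[v]\nu\mu=\E_{x\sim\nu}\,\KL{\nu_v^{x_{-v}}}{\mu_v^{x_{-v}}},\qquad \FI\nu\mu=\sum_{v}\FI[v]\nu\mu .
\]
If $F=\nu/\mu$, then $\KL\nu\mu=\Ent_\mu F$ and $\FI[v]\nu\mu=\mu(\Ent_vF)$.

\begin{definition}[anchored entropic independence]\label{def:anchor}
Let $A,\rho\ge0$. The distribution $\mu$ has \emph{$(A,\rho)$-anchored entropic independence} if, for every $\Lambda\subsetneq V$, every configuration $\tau$ on $\Lambda$, and every distribution $\nu$ of full support on $\prod_{v\notin\Lambda}Q_v$,
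\begin{equation}\label{eq:anchor}
\sum_{v\notin\Lambda}\KL{\nu_v}{\mu^\tau_v}\le A\cdot\FI\nu{\mu^\tau}+\rho\cdot\KL\nu{\mu^\tau}.
\end{equation}
\end{definition}

The case $A=0$ is the entropic independence of Anari, Jain, Koehler, Pham and Vuong~\cite{EI1}, imposed under all pinnings. There $\rho$ must be at least $1$, and the usual local-to-global argument gives a tensorization constant of order $n^{\rho-1}$. The additional term ties the marginals to the entropy that the Glauber dynamics dissipates. It makes $\rho<1$ possible, and then the dependence on $n$ disappears.

\begin{theorem}[main technical theorem]\label{thm:l2g}
If $\mu$ has $(A,\rho)$-anchored entropic independence with $\rho<1$, then every distribution $\nu$ on $\Omega$ satisfies
\[
\KL\nu\mu\le\frac{A}{1-\rho}\,\FI\nu\mu .
\]
\end{theorem}

The left side of~\eqref{eq:anchor} involves only single-variable marginals. So the theorem reduces an inequality about arbitrary functions to one that can be tested against linear statistics $\sum_vh_v(x_v)$.

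\section{The Freezing Coupling and Proofs Outline}

\subsection{The freezing coupling}

For $c>0$, let $\G(c)$ be the class of Gibbs distributions with $\|\Phi\|\le c$, each taken together with its fields and factors. Adding a constant to a factor changes neither $\mu$ nor $\|\Phi\|$. From now on we assume that
\[
\min\phi_a=0,\qquad \max\phi_a=\alpha_a=\osc\phi_a .
\]

\begin{center}
\fbox{\begin{minipage}{0.9\linewidth}
\textbf{The freezing coupling}
\begin{enumerate}
\item Draw $X\sim\mu$.
\item Given $X$, activate each factor $a$ independently with probability $1-e^{-\phi_a(X)}$.
\item Let $U$ be the union of the scopes of the active factors. The variables in $U$ are \emph{frozen}, and the others are \emph{free}.
\end{enumerate}
\end{minipage}}
\end{center}

This is the construction of Edwards and Sokal~\cite{ES}. The conditional probability that $v$ is free given $X=x$ is
\begin{equation}\label{eq:r}
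r_v(x)=\exp\Big(-\sum_{a:\,v\in S_a}\phi_a(x)\Big)\in[e^{-c},1].
\end{equation}

\begin{proposition}\label{prop:ES}
Given the set of active factors and $X_U$, the free variables are independent, and each free $X_v$ has law $\pi_v$.
\end{proposition}

\begin{proof}
The probability that $X=x$ and the active set is $\mathcal A$ is proportional to $\pi(x)\prod_{a\in\mathcal A}(e^{\phi_a(x)}-1)$. The product over $\mathcal A$ depends only on $x_U$.
\end{proof}

When the arities are large, the active factors can form a giant component, so we make no use of percolation. The coupling serves to split a linear statistic. If $\pi_v(h_v)=0$ for all $v$, we write
\[
\sum_vh_v(x_v)=\underbrace{\sum_vr_v(x)h_v(x_v)}_{\text{free part}}+\underbrace{\sum_v(1-r_v(x))h_v(x_v)}_{\text{frozen part}} .
\]
The frozen part will give the term $\rho\cdot D$ in~\eqref{eq:anchor}, and the free part will give the term $A\cdot I$. There is one key lemma for each.

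\subsection{Concentration of the frozen part via spectral independence}

For $c\in(0,1)$, put
\[
\gamma(c)=\frac{e^c}{1-c}-e^{-c}.
\]
Note that $\gamma(c)=3c+O(c^2)$ as $c\to0$.

\begin{lemma}[concentration lemma]\label{lem:conc}
Let $\mu\in\G(c)$ with $c<1$, and let $h_v:Q_v\to\mathbb R$ satisfy $\pi_v(h_v)=0$ for each $v$. Then
\[
\log\mu\Big(\exp\sum_v(1-r_v)h_v\Big)\le\sum_v\mu_v(h_v)+\gamma(c)\sum_v\log\pi_v(e^{h_v}).
\]
\end{lemma}

The frozen part is nonlinear, and a change of one coordinate can alter all of its terms. We therefore bound it indirectly. A spectral independence estimate, valid under all external fields, shows that the whole linear statistic fluctuates only slightly more than it would under $\pi$. By Proposition~\ref{prop:ES}, the free variables already supply almost all of this fluctuation. Only a fraction $\gamma(c)$ is left for the frozen part.

\subsection{Comparing the free part with Glauber dynamics}

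Let $\nu$ have full support on $\Omega$. For $i\in Q_v$, define
\begin{equation}\label{eq:p}
\bar r_v(i)=\E_{x\sim\nu}[\,r_v(x)\mid x_v=i\,],\qquad p_v(i)\propto\frac{\pi_v(i)}{\bar r_v(i)},
\end{equation}
where $p_v$ is normalized to be a distribution. If $\nu$ has the same conditional laws at $v$ as $\mu$, then $\nu_v=p_v$. The next lemma is a robust form of this identity.

\begin{lemma}[comparison lemma]\label{lem:comp}
For $\mu\in\G(c)$ and every $v\in V$, we have $\KL{\nu_v}{p_v}\le e^c\,\FI[v]\nu\mu$.
\end{lemma}

It remains to compare $p_v$ with $\mu_v$. We do this by applying Lemma~\ref{lem:conc} to a multiple of the centered function $\log(p_v/\mu_v)$. The outcome is the following.

\begin{theorem}\label{thm:anchor}
Let $c\in(0,1)$, $\lambda\in[1,1/c]$ and $s,t>0$ satisfy
\begin{equation}\label{eq:cond}
s\,e^{c+2cs}+\lambda\,\gamma(c)\,t\,e^{2ct}\le(2\lambda-1)e^{-c}.
\end{equation}
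Then every $\mu\in\G(c)$ has $(A,\rho)$-anchored entropic independence with $A=e^c(1+1/s)$ and $\rho=\lambda/t$.
\end{theorem}

\subsection{Wrapping up}

\begin{proof}[Proof of Theorem~\ref{thm:AT}]
Both sides of~\eqref{eq:AT} are homogeneous in $F$, so we may take $F=\nu/\mu$ for a distribution $\nu$. By Theorems~\ref{thm:l2g} and~\ref{thm:anchor}, the inequality holds with constant
\[
\frac{e^c(1+1/s)}{1-\lambda/t}
\]
whenever the hypotheses of Theorem~\ref{thm:anchor} hold and $\lambda<t$.

Take $c=1/10$, $\lambda=1$, $s=1/5$ and $t=3/2$. Then $\gamma(c)<0.324$, $te^{2ct}<2.025$ and $se^{c+2cs}<0.231$. So the left side of~\eqref{eq:cond} is below $0.89$, while the right side exceeds $0.9$. The resulting constant is $18e^{1/10}<20$. It also serves for every smaller $c$.

For small $c$, take $\lambda=s=c^{-1/2}$ and $t=1/(10c)$. After division by $\lambda$, the two sides of~\eqref{eq:cond} tend to $1+0.3e^{1/5}<1.4$ and to $2$ as $c\to0$. Hence~\eqref{eq:cond} holds for all sufficiently small $c$, and the constant is $e^c(1+\sqrt c)/(1-10\sqrt c)=1+O(\sqrt c)$.
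\end{proof}

Theorem~\ref{thm:mix} and the two corollaries are deduced from Theorem~\ref{thm:AT} in Section~\ref{sec:app}.

\subsection{Related work and open problems}

Logarithmic Sobolev inequalities and entropy tensorization under weak-dependence conditions of Dobrushin type were proved by Zegarli\'nski~\cite{Zeg}, Caputo, Menz and Tetali~\cite{CMT}, and Marton~\cite{Marton}. Recent results for unbounded degrees, such as~\cite{Multi,YZ}, concern pairwise interactions.

Three lines of work on higher arities are closest to ours. Anari, Jain, Koehler, Pham and Vuong~\cite{Univ} treat Hamiltonians on the Boolean cube whose discrete Hessian has small operator norm everywhere. Barvinok~\cite{Bar} proves that the partition function has no zeros when the factors have arity $r$, the degree is $\Delta$, and the Lipschitz constants are at most a small multiple of $1/(\Delta\sqrt r)$. Both hypotheses are incomparable with ours, and both exclude the parity example of the introduction for large $r$. The sampling local lemma~\cite{LLL} handles hard constraints that are rarely violated. Its condition involves the number of constraints that meet a given one, which can grow with the arity.

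Several ingredients of the proof are borrowed. The freezing coupling is from~\cite{ES}. The proof of Lemma~\ref{lem:SI} applies the decomposition behind the field dynamics of~\cite{CFYZ} to the configurations of whole factors, and runs a trickle-down argument along it in the manner of~\cite{AKV,CCCYZ}; see also~\cite{CE}. Its base case is the variance drop lemma of Madiman and Barron~\cite{MB}. That variance bound is only a tool here, and we claim no novelty for it. Revealing variables one at a time to decompose entropy goes back at least to Lu and Yau~\cite{LY}, and Lemma~\ref{lem:comp} is in the spirit of Stein's method. The contribution of this paper is the passage to entropy with no loss in $n$ or in the arity, which to our knowledge is new.

Two problems remain open. The first is to find the largest constant that can replace $1/10$ in Theorem~\ref{thm:mix}. The second is to prove the analogue of~\eqref{eq:AT} for arbitrary weighted blocks. Our proof of Theorem~\ref{thm:l2g} uses that $I$ decreases in proportion to the number of pinned variables, and this fails for blocks.

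\subsection{Organization of the paper}

Section~\ref{sec:prelim} collects elementary facts. Section~\ref{sec:l2g} proves Theorem~\ref{thm:l2g}. Sections~\ref{sec:comp} and~\ref{sec:conc} prove the comparison lemma and the concentration lemma, and Section~\ref{sec:anchor} combines them to prove Theorem~\ref{thm:anchor}. Section~\ref{sec:app} contains the applications.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Logarithms are natural. We write $q(f)$ for the mean of $f$ under a distribution $q$, and $(q-q')(f)=q(f)-q'(f)$. A function on $Q_v$ is also regarded as a function on $\Omega$.

\subsection{Entropy and variance}

We use the chain rule and the convexity of relative entropy, together with the variational inequality
\begin{equation}\label{eq:DV}
q'(f)\le\KL{q'}{q}+\log q(e^f).
\end{equation}
Since $\Var_qf=\min_mq((f-m)^2)$, we have
\begin{equation}\label{eq:varcomp}
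q'\le Cq\quad\Longrightarrow\quad\Var_{q'}f\le C\Var_qf .
\end{equation}
The second derivative of $u\mapsto\log q(e^{uf})$ is the variance of $f$ under the distribution proportional to $qe^{uf}$. For $u\ge0$, that distribution is at most $e^{u\osc f}q$. Taylor's formula therefore gives
\begin{equation}\label{eq:mgf}
\log q\big(e^{t(f-q(f))}\big)\le\frac{t^2}2e^{t\osc f}\Var_qf\qquad(t\ge0).
\end{equation}

\subsection{Flat distributions and closure properties}

Call a positive distribution $q$ on $Q_v$ \emph{$c$-flat} if $\osc\log(q/\pi_v)\le c$.

\begin{fact}\label{fact:flat}
\begin{enumerate}
\item A $c$-flat distribution satisfies $e^{-c}\pi_v\le q\le e^c\pi_v$.
\item Mixtures and normalized weighted geometric means of $c$-flat distributions are $c$-flat.
\item If $\mu\in\G(c)$, then every $\mu_v^{x_{-v}}$ and every $\mu_v$ is $c$-flat.
\item The class $\G(c)$ is closed under pinning and under any change of the fields.
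\end{enumerate}
\end{fact}

\begin{proof}
For (1), the ratio $q/\pi_v$ has mean $1$ under $\pi_v$. For (2), flatness says that $q(i)/\pi_v(i)\le e^cq(j)/\pi_v(j)$ for all $i,j$, and both operations preserve these inequalities. For (3), note that
\begin{equation}\label{eq:cond-law}
\mu_v^{x_{-v}}(i)\propto\frac{\pi_v(i)}{r_v(i,x_{-v})},
\end{equation}
and that $\mu_v$ is a mixture of these laws. For (4), fixing coordinates enlarges neither scopes nor oscillations, a fully pinned factor can be dropped, and the fields do not enter~\eqref{eq:norm}.
\end{proof}

\section{From Anchored Entropic Independence to Tensorization}\label{sec:l2g}

\begin{proof}[Proof of Theorem~\ref{thm:l2g}]
Since $\mu$ has full support, both sides are continuous in $\nu$. So we may assume that $\nu$ has full support.

Let $v_1,\dots,v_n$ be a uniformly random ordering of $V$, and independently let $Y\sim\nu$. Let $\tau_k$ be the restriction of $Y$ to $\{v_1,\dots,v_k\}$. For $0\le k<n$, define
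\[
a_k=\E\,\KL{\nu^{\tau_k}_{v_{k+1}}}{\mu^{\tau_k}_{v_{k+1}}}.
\]
We apply~\eqref{eq:anchor} to $\nu^{\tau_k}$ and $\mu^{\tau_k}$, and compute the expectation of each of its three terms.
\begin{itemize}
\item The variable $v_{k+1}$ is uniform among the $n-k$ unpinned ones, so the left side has expectation $(n-k)a_k$.
\item By the chain rule, $\E\,\KL{\nu^{\tau_k}}{\mu^{\tau_k}}=\sum_{j=k}^{n-1}a_j$.
\item Fix the ordering and an unpinned variable $v$. The mean of $\FI[v]{\nu^{\tau_k}}{\mu^{\tau_k}}$ over $Y$ is $\FI[v]\nu\mu$, because both quantities condition on all variables other than $v$. Each variable is unpinned with probability $(n-k)/n$. Hence $\E\,\FI{\nu^{\tau_k}}{\mu^{\tau_k}}=\frac{n-k}n\FI\nu\mu$.
\end{itemize}
Dividing by $n-k$ gives
\[
a_k\le\frac An\FI\nu\mu+\frac\rho{n-k}\sum_{j=k}^{n-1}a_j\le\frac An\FI\nu\mu+\rho\max_ja_j .
\]
This holds for every $k$, so $(1-\rho)\max_ja_j\le\frac An\FI\nu\mu$. Finally, $\KL\nu\mu=\sum_ja_j\le n\max_ja_j$.
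\end{proof}

\section{Comparing the Free Part with Glauber Dynamics}\label{sec:comp}

\begin{proof}[Proof of Lemma~\ref{lem:comp}]
Let $z=\nu(r_v)=\nu_v(\bar r_v)$. Define two functions on $Q_v$ by
\[
m=\frac{z\,\pi_v}{\bar r_v},\qquad g=\log\frac{\nu_v}{m}.
\]
Then $m$ is a positive multiple of $p_v$, and $\pi_v(e^g)=\nu_v(\bar r_v)/z=1$.

Fix $x_{-v}$. Since $0\le r_v\le1$, convexity gives $e^{r_vg}\le1+r_v(e^g-1)$. By~\eqref{eq:cond-law}, the measure $r_v\mu_v^{x_{-v}}$ is proportional to $\pi_v$. Hence
\[
\mu_v^{x_{-v}}(e^{r_vg})\le1+\mu_v^{x_{-v}}\big(r_v(e^g-1)\big)=1 .
\]
Apply~\eqref{eq:DV} to $\nu_v^{x_{-v}}$ and $\mu_v^{x_{-v}}$ with the function $r_vg$, and average over $x\sim\nu$. This gives
\begin{equation}\label{eq:score}
\nu_v(\bar r_vg)=\nu(r_vg)\le\FI[v]\nu\mu .
\end{equation}

We now bound the left side from below. The sums $\sum_i\bar r_v(i)\nu_v(i)$ and $\sum_i\bar r_v(i)m(i)$ both equal $z$, so
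\[
\nu_v(\bar r_vg)=\sum_{i\in Q_v}\bar r_v(i)\Big[\nu_v(i)\log\frac{\nu_v(i)}{m(i)}-\nu_v(i)+m(i)\Big].
\]
Each bracket is nonnegative, and $\bar r_v\ge e^{-c}$. With $M=\sum_im(i)$, the brackets sum to
\[
\KL{\nu_v}{p_v}+M-1-\log M\ge\KL{\nu_v}{p_v}.
\]
Thus $\nu_v(\bar r_vg)\ge e^{-c}\KL{\nu_v}{p_v}$, and~\eqref{eq:score} completes the proof.
\end{proof}

\section{Concentration of the Frozen Part}\label{sec:conc}

\subsection{Spectral independence for functions of blocks}

A \emph{packing} is a finite family of nonempty sets $B_j\subseteq V$ with weights $\theta_j>0$, such that $\sum_{j:\,v\in B_j}\theta_j\le1$ for every $v$. Let $\omega$ be a distribution on $\Omega$, not necessarily of full support. Call $\omega$ \emph{$\kappa$-independent} if
\begin{equation}\label{eq:BL}
\Var_\omega\Big(\sum_j\theta_jg_j\Big)\le\kappa\sum_j\theta_j\Var_\omega g_j
\end{equation}
for every packing and all functions $g_j$ that depend only on $x_{B_j}$. For the packing by singletons of weight one, this is a spectral independence bound. We allow general blocks because the induction below needs them.

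Inequality~\eqref{eq:BL} implies that every $f:\Omega\to\mathbb R$ satisfies
\begin{equation}\label{eq:BLdual}
\sum_j\theta_j\Var_\omega\big(\E_\omega[f\mid x_{B_j}]\big)\le\kappa\Var_\omega f .
\end{equation}
Indeed, let $T$ be the left side and take $g_j=\E_\omega[f\mid x_{B_j}]$. Then $T=\Cov_\omega(f,\sum_j\theta_jg_j)\le\sqrt{\Var_\omega f\cdot\kappa T}$.

\begin{lemma}\label{lem:SI}
If $c<1$, then every $\mu\in\G(c)$ is $\frac1{1-c}$-independent.
\end{lemma}

\begin{proof}
In this proof, pinnings are regarded as distributions on $\Omega$, and only configurations of positive probability are pinned. The empty pinning is included.

\emph{Product distributions.} These are $1$-independent. To see this, write $g_j=\sum_{T\subseteq B_j}g_j^T$ for the orthogonal Hoeffding decomposition. For $T\ne\emptyset$, the weights of the blocks containing $T$ sum to at most one. So Cauchy--Schwarz gives $\|\sum_j\theta_jg_j^T\|_2^2\le\sum_j\theta_j\|g_j^T\|_2^2$. Summing over $T\neq\emptyset$ gives~\eqref{eq:BL} with $\kappa=1$.

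\emph{One step.} Suppose that all pinnings of $\omega$ are $\kappa$-independent. Let $\delta>0$ and $\omega'\propto(1+\delta\Phi)\omega$. We claim that all pinnings of $\omega'$ are $\kappa(1+\delta c\kappa)$-independent. Reweighting commutes with pinning, so it suffices to treat $\omega'$ itself.

For a configuration $\xi$ on $S_a$, let $\omega^{a,\xi}$ be $\omega$ conditioned on $x_{S_a}=\xi$. Because the factors are nonnegative, $\omega'$ is the mixture
\[
\omega'=b_0\,\omega+\sum_{a,\xi}b_{a,\xi}\,\omega^{a,\xi},\qquad b_0=\frac1{1+\delta\omega(\Phi)},\qquad b_{a,\xi}=b_0\,\delta\,\phi_a(\xi)\,\omega_{S_a}(\xi).
\]
Let $\overline{\Var}f=b_0\Var_\omega f+\sum_{a,\xi}b_{a,\xi}\Var_{\omega^{a,\xi}}f$. The law of total variance gives $\overline{\Var}f\le\Var_{\omega'}f$. In the other direction,
\begin{align*}
\Var_{\omega'}f\le\omega'\big((f-\omega(f))^2\big)
&=\overline{\Var}f+\sum_{a,\xi}b_{a,\xi}\big(\omega^{a,\xi}(f)-\omega(f)\big)^2\\
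&\le\overline{\Var}f+b_0\delta\sum_a\alpha_a\Var_\omega\big(\E_\omega[f\mid x_{S_a}]\big)\\
&\le\overline{\Var}f+\delta c\kappa\,b_0\Var_\omega f\\
&\le(1+\delta c\kappa)\overline{\Var}f .
\end{align*}
The third line is~\eqref{eq:BLdual} for the packing formed by the scopes $S_a$ with $\alpha_a>0$ and the weights $\alpha_a/c$. Now take $f=\sum_j\theta_jg_j$. Every component of the mixture is $\kappa$-independent, so
\[
\overline{\Var}f\le\kappa\sum_j\theta_j\overline{\Var}g_j\le\kappa\sum_j\theta_j\Var_{\omega'}g_j .
\]
This proves the claim.

\emph{Iteration.} Start from $\pi$ with $\kappa_0=1$, and apply the step $N$ times with $\delta=1/N$. The constants $\kappa_{k+1}=\kappa_k(1+\delta c\kappa_k)$ satisfy $1/\kappa_{k+1}\ge1/\kappa_k-\delta c$. Hence the distribution proportional to $(1+\Phi/N)^N\pi$ is $\frac1{1-c}$-independent. It converges to $\mu$ as $N\to\infty$, and~\eqref{eq:BL} passes to the limit.
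\end{proof}

\subsection{Removing the free variables (proof of Lemma~\ref{lem:conc})}

Put $\ell=\sum_vh_v$, and let
\[
L(u)=\log\mu(e^{u\ell}),\qquad L_v(u)=\log\pi_v(e^{uh_v}).
\]
Then $L_v(0)=L_v'(0)=0$ and $L_v\ge0$.

We first bound $L(1)$ from above. The distribution $\mu^{(u)}\propto e^{u\ell}\mu$ has the same factors as $\mu$, and has fields $\pi_v^{(u)}\propto e^{uh_v}\pi_v$. So it belongs to $\G(c)$, and $\mu_v^{(u)}\le e^c\pi_v^{(u)}$ by Fact~\ref{fact:flat}. Lemma~\ref{lem:SI} for singletons and~\eqref{eq:varcomp} give
\[
L''(u)=\Var_{\mu^{(u)}}\ell\le\frac1{1-c}\sum_v\Var_{\mu_v^{(u)}}h_v\le\frac{e^c}{1-c}\sum_vL_v''(u).
\]
Integrating against $(1-u)\,du$ on $[0,1]$ yields
\begin{equation}\label{eq:upper}
L(1)\le\mu(\ell)+\frac{e^c}{1-c}\sum_vL_v(1).
\end{equation}

Next we bound $L(1)$ from below, using the freezing coupling:
\begin{align*}
e^{L(1)}&=\E\exp\Big(\sum_{v\in U}h_v(X_v)+\sum_{v\notin U}L_v(1)\Big)\\
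&\ge\E\exp\Big(\sum_v(1-r_v(X))h_v(X_v)+\sum_vr_v(X)L_v(1)\Big)\\
&\ge\exp\Big(e^{-c}\sum_vL_v(1)\Big)\cdot\mu\Big(\exp\sum_v(1-r_v)h_v\Big).
\end{align*}
The first line integrates out the free variables by Proposition~\ref{prop:ES}. The second is Jensen's inequality conditionally on $X$. The third uses $r_v\ge e^{-c}$ and $L_v(1)\ge0$. Taking logarithms and comparing with~\eqref{eq:upper} proves the lemma.\qed

\section{Anchored Entropic Independence of Many-Body Spin Systems}\label{sec:anchor}

This section proves Theorem~\ref{thm:anchor}. Since $\G(c)$ is closed under pinning, it is enough to prove~\eqref{eq:anchor} for $\Lambda=\emptyset$. Fix $\mu\in\G(c)$ and a distribution $\nu$ of full support. Let $\bar r_v$ and $p_v$ be as in~\eqref{eq:p}.

\subsection{The test functions}

Define
\[
h_v=\log\frac{p_v}{\mu_v}-\pi_v\Big(\log\frac{p_v}{\mu_v}\Big),\qquad\sigma_v^2=\pi_v(h_v^2).
\]
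Both $p_v$ and $\mu_v$ are $c$-flat, so $\osc h_v\le2c$. We claim that
\begin{equation}\label{eq:twoKL}
\KL{p_v}{\mu_v}\ge\tfrac12e^{-c}\sigma_v^2\qquad\text{and}\qquad\KL{\mu_v}{p_v}\ge\tfrac12e^{-c}\sigma_v^2 .
\end{equation}
Let $\psi(u)=\log\sum_i\mu_v(i)^{1-u}p_v(i)^u$, so that $\psi(0)=\psi(1)=0$. For $u\in[0,1]$, the number $\psi''(u)$ is the variance of $h_v$ under a normalized geometric mean of $\mu_v$ and $p_v$. By Fact~\ref{fact:flat} and~\eqref{eq:varcomp}, it is at least $e^{-c}\sigma_v^2$. Now~\eqref{eq:twoKL} follows from
\[
\KL{p_v}{\mu_v}=\psi'(1)=\int_0^1u\,\psi''(u)\,du,\qquad\KL{\mu_v}{p_v}=-\psi'(0)=\int_0^1(1-u)\psi''(u)\,du .
\]

\subsection{The frozen part}

Set
\[
G_v=\nu\big((1-r_v)h_v\big)-\mu_v(h_v)=\nu_v\big((1-\bar r_v)h_v\big)-\mu_v(h_v).
\]
Apply~\eqref{eq:DV} to $\nu$ and $\mu$ with the function $t\sum_v(1-r_v)h_v$. Bound its exponential moment by Lemma~\ref{lem:conc} for the functions $th_v$, and then by~\eqref{eq:mgf}. After division by $t$, this gives
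\begin{equation}\label{eq:G}
\sum_vG_v\le\frac1t\KL\nu\mu+\frac{\gamma(c)\,t\,e^{2ct}}2\sum_v\sigma_v^2 .
\end{equation}

\subsection{An estimate at a single variable}

The measure $\bar r_vp_v$ is proportional to $\pi_v$, so $p_v(\bar r_vh_v)=0$. Also, $(p_v-\mu_v)(h_v)=\KL{p_v}{\mu_v}+\KL{\mu_v}{p_v}$. Therefore
\[
G_v=(\nu_v-p_v)\big((1-\bar r_v)h_v\big)+\KL{p_v}{\mu_v}+\KL{\mu_v}{p_v}.
\]
Splitting $\log(\nu_v/\mu_v)=\log(\nu_v/p_v)+\log(p_v/\mu_v)$ gives
\[
\KL{\nu_v}{\mu_v}=\KL{\nu_v}{p_v}+(\nu_v-p_v)(h_v)+\KL{p_v}{\mu_v}.
\]
Subtract $\lambda$ times the first identity from the second. With $w_v=\big(1-\lambda(1-\bar r_v)\big)h_v$, we obtain
\begin{equation}\label{eq:id}
\KL{\nu_v}{\mu_v}-\lambda G_v=\KL{\nu_v}{p_v}+(\nu_v-p_v)(w_v)-(\lambda-1)\KL{p_v}{\mu_v}-\lambda\KL{\mu_v}{p_v}.
\end{equation}

Since $0\le1-\bar r_v\le c$ and $\lambda\le1/c$, the value $w_v(i)$ lies between $0$ and $h_v(i)$. Moreover $\min h_v\le0\le\max h_v$, because $\pi_v(h_v)=0$. Hence
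\[
\osc w_v\le2c,\qquad\Var_{p_v}w_v\le p_v(h_v^2)\le e^c\sigma_v^2 .
\]
By~\eqref{eq:DV} with the function $s(w_v-p_v(w_v))$, and by~\eqref{eq:mgf},
\[
(\nu_v-p_v)(w_v)\le\frac1s\KL{\nu_v}{p_v}+\frac{s\,e^{c+2cs}}2\sigma_v^2 .
\]
Insert this bound, \eqref{eq:twoKL} and Lemma~\ref{lem:comp} into~\eqref{eq:id}. As $\lambda\ge1$, the result is
\begin{equation}\label{eq:site}
\KL{\nu_v}{\mu_v}\le e^c\Big(1+\frac1s\Big)\FI[v]\nu\mu+\lambda G_v+\frac{s\,e^{c+2cs}-(2\lambda-1)e^{-c}}2\,\sigma_v^2 .
\end{equation}

\subsection{Summing over the variables (proof of Theorem~\ref{thm:anchor})}

Sum~\eqref{eq:site} over $v$ and use~\eqref{eq:G}. The total coefficient of $\sum_v\sigma_v^2$ is
\[
\tfrac12\Big(s\,e^{c+2cs}+\lambda\gamma(c)\,t\,e^{2ct}-(2\lambda-1)e^{-c}\Big),
\]
which is nonpositive by~\eqref{eq:cond}. What remains is
\[
\sum_v\KL{\nu_v}{\mu_v}\le e^c\Big(1+\frac1s\Big)\FI\nu\mu+\frac\lambda t\KL\nu\mu ,
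\]
as required.\qed

\section{Mixing Time and Other Consequences}\label{sec:app}

Throughout this section $c=1/10$. Every scope is nonempty, so
\begin{equation}\label{eq:total}
\osc\Phi\le\sum_a\alpha_a\le cn .
\end{equation}

\subsection{Mixing time (proof of Theorem~\ref{thm:mix})}

Let $P_v$ be the update at $v$, and let $P=\frac1n\sum_vP_v$. The chain rule gives $\KL{\nu P_v}\mu=\KL\nu\mu-\FI[v]\nu\mu$. By convexity and Theorem~\ref{thm:AT},
\begin{equation}\label{eq:decay}
\KL{\nu P}\mu\le\KL\nu\mu-\frac1n\FI\nu\mu\le\Big(1-\frac1{20n}\Big)\KL\nu\mu .
\end{equation}

A burn-in period removes the dependence on the fields. Start from any state and run $T_0=\lceil n\log(2n/\eps)\rceil$ steps. With probability at least $1-\eps/2$, every variable is chosen. Condition on a sequence of chosen variables with this property, and let $\nu$ be the resulting law at time $T_0$.

To end at $x$, the last update of each variable $v$ must return $x_v$. Given the past, this has probability at most $e^c\pi_v(x_v)$ by Fact~\ref{fact:flat}. Hence $\nu\le e^{cn}\pi$. By~\eqref{eq:total} we have $\mu\ge e^{-cn}\pi$. Therefore $\KL\nu\mu\le2cn=n/5$.

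After $T_1=\lceil20n\log(n/\eps^2)\rceil$ further steps, \eqref{eq:decay} brings the relative entropy down to at most $\eps^2/5$. By Pinsker's inequality, the total variation distance is then at most $\eps/2$. Removing the conditioning adds at most $\eps/2$. Finally, $T_0+T_1\le45n\log(n/\eps)$ when $\eps\le1/2$.\qed

\subsection{Continuous spins (proof of Corollary~\ref{cor:HS})}

We first extend~\eqref{eq:AT}, with constant $20$, to measurable $F$ with $0<\inf F\le\sup F<\infty$. For each $v$, take an increasing sequence of finite partitions of $\mathbb R^{d_v}$ that generates the Borel sets, and discard the cells of $\pi_v$-measure zero. Replace $F$ and each $\phi_a$ by their conditional expectations under $\pi$ given the $k$-th product partition. Because $\pi$ is a product measure, this preserves the scopes. It does not increase oscillations. So Theorem~\ref{thm:AT} applies to the resulting finite system.

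As $k\to\infty$, these functions converge boundedly and almost surely, by the martingale convergence theorem. We have
\[
\mu(\Ent_vF)=\mu(F\log F)-\mu(F_v\log F_v),\qquad F_v=\frac{\int Fe^\Phi\,d\pi_v}{\int e^\Phi\,d\pi_v}.
\]
Hence both sides of~\eqref{eq:AT} converge, by bounded convergence.

Now let $f$ be bounded and smooth, and take $F=f^2+\delta$ with $\delta>0$. The conditional law of $x_v$ has a density with respect to $\pi_v$ whose largest and smallest values differ by a factor of at most $e^c$. By the Holley--Stroock lemma~\cite{HS}, such a change of measure multiplies a logarithmic Sobolev constant by at most $e^c$. Since $|\nabla_v\sqrt F|\le|\nabla_vf|$, we get
\[
\Ent_\mu(f^2+\delta)\le20e^cC\sum_v\mu(|\nabla_vf|^2)\le23\,C\,\mu(|\nabla f|^2).
\]
Letting $\delta\to0$ completes the proof.\qed

\subsection{Approximate counting (proof of Corollary~\ref{cor:count})}

This argument does not use the normalization $\min\phi_a=0$. For $0\le j<n$, let $\mu^{[j]}\propto e^{j\Phi/n}\pi$, and let $W=e^{\Phi/n}$. Then $Z=\prod_j\mu^{[j]}(W)$, and each $\mu^{[j]}$ lies in $\G(c)$.

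Apply Lemma~\ref{lem:SI} to $\mu^{[j]}$ with the blocks $S_a$, the weights $\alpha_a/c$ and the functions $c\phi_a/\alpha_a$, omitting constant factors. This gives
\[
\Var_{\mu^{[j]}}\Phi\le\frac1{1-c}\sum_a\frac{c\,\alpha_a}4\le\frac{c^2n}{4(1-c)}.
\]
By~\eqref{eq:total}, $\max W\le e^c\mu^{[j]}(W)$. Consequently
\[
\frac{\Var_{\mu^{[j]}}W}{\mu^{[j]}(W)^2}\le\frac{e^{2c}}{n^2}\Var_{\mu^{[j]}}\Phi\le\frac1n .
\]
For independent $X^{j}\sim\mu^{[j]}$, the product $\prod_jW(X^{j})$ thus has mean $Z$ and variance at most $((1+1/n)^n-1)Z^2\le2Z^2$. By Chebyshev's inequality, the average of $m=\lceil16\eps^{-2}\rceil$ independent copies lies within $(1\pm\eps)Z$ with probability at least $7/8$.

Generate each of the $mn$ samples by the Glauber dynamics, to within total variation distance $1/(8mn)$. By Theorem~\ref{thm:mix}, each sample takes $O(n\log(n/\eps))$ updates. The failure probability increases by at most $1/8$.\qed

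\end{document}
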